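\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathscr B}
\newcommand{\Pri}{\mathcal P}
\newcommand{\frS}{\mathfrak S}
\newcommand{\frI}{\mathfrak I}
\newcommand{\maj}{\mathfrak M}
\newcommand{\mnr}{\mathfrak m}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\rank}{\operatorname{rank}}

\begin{document}

\title{The optimal error term for systems of quadratic forms in many variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose that $R$ integral quadratic forms in $n\geq 4R+1$ variables define a smooth complete intersection. We show that they have $cP^{n-2R}+O(P^{n-2R-1}+P^{n/2+\epsilon})$ common integer zeros in a box of size $P$, where $c$ is the product of local densities. For $c>0$ this error term is best possible when $n\geq 4R+3$, and best possible apart from the $\epsilon$ when $n=4R+2$. The theorems of Rydin Myerson, for $n\geq 9R$, and of Kim and Yeon, for $n\geq 4R+1$, save an unspecified power of $P$. We also obtain the optimal error term for all the singular systems in Rydin Myerson's theorem. For smoothly weighted counts we obtain the error $O(P^{n/2+\epsilon})$ when $4R<n\leq 4R+4$. The main tool is a mean value estimate on the minor arcs, proved by multiplying the frequency by many different primes.
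\end{abstract}

\section{Introduction}

\subsection{Results}

Let $F_1,\dots,F_R\in\Z[x_1,\dots,x_n]$ be quadratic forms, and let $\B\subset[-1,1]^n$ be a box with sides parallel to the axes. For $P\geq1$ put
\[
N(P)=\#\{x\in\Z^n: x/P\in\B,\ F_1(x)=\dots=F_R(x)=0\}.
\]
We call the system \emph{nonsingular} if its Jacobian matrix has rank $R$ at every nonzero complex zero, so that it defines a smooth complete intersection. This paper is about the error term in the following theorem.

\begin{theorem}[Rydin Myerson \cite{RM}, Kim and Yeon \cite{KY}]\label{thm:old}
Assume one of the following.
\begin{enumerate}
\item[(a)] The forms define a projective variety of dimension $n-1-R$, and $\beta_1F_1+\dots+\beta_RF_R$ has rank greater than $8R$ for every nonzero $\beta\in\R^R$.
\item[(b)] The system is nonsingular, $n\geq 4R+1$ and $\B=[-1,1]^n$.
\end{enumerate}
Then there is $\delta>0$ such that
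\begin{equation}\label{eq:HL}
N(P)=\frS\frI P^{n-2R}+O(P^{n-2R-\delta}).
\end{equation}
\end{theorem}

The singular series $\frS$ and singular integral $\frI$ are defined in \eqref{eq:densities}. Their product is positive if there is a nonsingular zero in the interior of $\B$ and one over each $\Q_p$; see \cite[\S4]{RM}.

Case (a) is due to Rydin Myerson, and it includes nonsingular systems with $n\geq 9R$. When $n=9R$ his proof yields an exponent $\delta=O(R^{-2})$. Case (b) is due to Kim and Yeon, who do not specify $\delta$. Our first theorem, proved in \S\ref{sec:proofs}, determines the best possible exponent for all $n\geq 4R+2$.

\begin{theorem}\label{thm:main}
If the system is nonsingular and $n\geq 4R+1$, then for every $\epsilon>0$ we have
\[
N(P)=\frS\frI P^{n-2R}+O\bigl(P^{n-2R-1}+P^{n/2+\epsilon}\bigr),
\]
uniformly in $\B$. In particular \eqref{eq:HL} holds with $\delta=1$ when $n\geq 4R+3$.
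\end{theorem}

If $\frS\frI>0$, the error is never $o(P^{n-2R-1})$, whatever the box. Indeed $N(P)$ can change only when $Pu\in\Z$ for a nonzero endpoint $u$ of a side of $\B$. So each unit interval contains a subinterval of length at least $1/(2n+1)$ on which $N(P)$ is constant. Across this subinterval the main term grows by $\gg P^{n-2R-1}$.

A smooth weight removes this obstruction. For a smooth function $\omega$ with compact support in $(-1,1)^n$, let $N_\omega(P)$ be the sum of $\omega(x/P)$ over the common zeros $x\in\Z^n$ of the $F_i$.

\begin{theorem}\label{thm:smooth}
If the system is nonsingular and $n\geq 4R+1$, then
\[
N_\omega(P)=\frS\frI_\omega P^{n-2R}+O(P^{n-2R-\delta+\epsilon}),
\]
where
\[
\delta=\begin{cases}
\dfrac n2-2R&\text{if }n\leq 4R+4,\\[2ex]
2+\dfrac{(n-4R-4)(n-R+1)}{n(R+1)}&\text{if }n\geq 4R+4.
\end{cases}
\]
Thus the error is $O(P^{n/2+\epsilon})$ when $n\leq 4R+4$.
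\end{theorem}

Singular systems are covered by a more general statement, which needs some notation.

\begin{definition}\label{def:kappa}
Write $\beta\cdot F=\beta_1F_1+\dots+\beta_RF_R$. Let $\rho$ be the least rank of $\beta\cdot F$ for $\beta\in\C^R\setminus\{0\}$. For a subspace $W\subset\Q^R$ let $r(W)$ be the greatest rank of $a\cdot F$ for $a\in W$. For $t>0$ put
\[
\kappa(t)=\min\Bigl\{\frac{t\rho}2-R-1,\ \min_{W\neq0}\Bigl(\frac{t\,r(W)}2-2\dim W\Bigr)\Bigr\},
\qquad \kappa=\kappa(1).
\]
\end{definition}

\begin{theorem}\label{thm:general}
If $\kappa>0$, then
\begin{align*}
N(P)&=\frS\frI P^{n-2R}+O\bigl(P^{n-2R-1}+P^{n-2R-\kappa+\epsilon}\bigr),\\
N_\omega(P)&=\frS\frI_\omega P^{n-2R}+O\bigl(P^{n-2R-\min\{2,\kappa\}+\epsilon}\bigr).
\end{align*}
\end{theorem}

The next lemma, proved at the end of \S\ref{sec:proofs}, estimates $\kappa$ in the two settings of Theorem~\ref{thm:old}.

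\begin{lemma}\label{lem:ranks}
\begin{enumerate}
\item[(i)] If the system is nonsingular and $n\geq 4R+1$, then
\[
\rho\geq n-R+1,\qquad \kappa\geq\frac n2-2R,\qquad \kappa\Bigl(\frac{4R+4}n\Bigr)\geq2.
\]
\item[(ii)] If $\rank(\beta\cdot F)\geq\min\{8R+1,\,4R+9\}$ for all nonzero $\beta\in\R^R$, then $\kappa\geq\frac32$.
\end{enumerate}
\end{lemma}

So in case (a) of Theorem~\ref{thm:old} one may always take $\delta=1$. This remains true if the rank is only assumed to be at least $4R+9$.

Some questions are left open. We prove nothing for $n\leq 4R$. For $n=4R+1$ we obtain every $\delta<\frac12$, and not $\delta=1$. In both situations one would have to beat the square-root bound $P^{n/2}$ for the minor arcs. One would also like the error $O(P^{n/2+\epsilon})$ in Theorem~\ref{thm:smooth} for all $n>4R+4$, but in that range we reach it only for $R=1$.

\subsection{Related work}

Birch \cite{Birch} proved \eqref{eq:HL} for nonsingular systems with $n\geq 2R^2+3R$. Dietmann \cite{Dietmann} and Schindler \cite{Schindler1} showed that it suffices for each nonzero rational combination of the forms to have rank greater than $2R(R+1)$. Rydin Myerson \cite{RM} obtained a condition linear in $R$ from a repulsion principle for large values of the exponential sum.

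For $R=1$ and $n\geq5$, Heath-Brown \cite{HB} gives the error $O(P^{n/2+\epsilon})$ with smooth weights, and $O(P^{(n-1)/2+\epsilon})$ if $n$ is odd. For $R=2$ there are weighted formulae with power savings due to Munshi \cite{Munshi} for $n\geq11$, and to Li, Rydin Myerson and Vishe \cite{LRV} for $n\geq10$. Lower order terms coming from the boundary of the box have been studied, for a single equation, by Vaughan and Wooley \cite{VW} and by Schindler \cite{Schindler2}.

The closest work to ours is that of Kim and Yeon \cite{KY}. Following G\"otze \cite{Gotze} and Buterus, G\"otze, Hille and Margulis \cite{BGHM}, they bound the exponential sum $S(\alpha)$ by the height of a lattice, and they estimate moments of this height by the method of Eskin, Margulis and Mozes \cite{EMM}. This gives
\begin{equation}\label{eq:sqrt}
\int|S(\alpha)|^t\dd\alpha\ll P^{tn/2+\epsilon}
\end{equation}
for $t<4R/n$, the integral being over $[0,1]^R$. The range of $t$ cannot be extended past $4R/n$, because of the major arcs. Combining it with Birch's pointwise bound saves about $P^{(n-4R)/(R+1)}$ on the minor arcs, which is very little when $R$ is large and $n$ is near $4R$.

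We use the same lattices, and the weighted height function of \cite{EMM} in the form given by Benoist and Quint \cite{BQ}. The new step is to pass between scales by the maps $\alpha\mapsto p\alpha$ and to average over the prime $p$. This distinguishes the minor arcs from the major arcs. It shows that on the minor arcs \eqref{eq:sqrt} holds up to $t=4(R+1)/n$.

\subsection{Notation}

We write $e(u)=e^{2\pi iu}$, and use $|\cdot|$ for the supremum norm and $\|\cdot\|$ for the distance to the nearest integer. Boxes have sides parallel to the axes. The \emph{denominator} of $b\in\Q^R$ is the least $q\geq1$ with $qb\in\Z^R$. Let $M(\alpha)$ be the Hessian matrix of $\alpha\cdot F$. It is symmetric, linear in $\alpha$, and integral when $\alpha\in\Z^R$.

From now on $\omega$ is either a smooth weight as above or the indicator function of $\B$. In the second case $N_\omega=N$ and $\frI_\omega=\frI$. Put
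\[
S(\alpha)=\sum_{x\in\Z^n}\omega(x/P)e(\alpha\cdot F(x)),\qquad\text{so that}\quad N_\omega(P)=\int_{[0,1]^R}S(\alpha)\dd\alpha .
\]
For $b\in\Q^R$ with denominator $q$, and for $\gamma\in\R^R$, put
\[
G(b)=q^{-n}\sum_{x\bmod q}e(b\cdot F(x)),\qquad
S_\infty(\gamma)=\int_{\R^n}\omega(x)e(\gamma\cdot F(x))\dd x,
\]
and define
\begin{equation}\label{eq:densities}
\frS=\sum_{b\in\Q^R/\Z^R}G(b),\qquad \frI_\omega=\int_{\R^R}S_\infty(\gamma)\dd\gamma .
\end{equation}
A smooth weight is a superposition of boxes, since
\begin{equation}\label{eq:superpose}
\omega(x)=\int_{[-1,1]^n}\partial_1\cdots\partial_n\omega(u)\,1_{[u_1,1]\times\dots\times[u_n,1]}(x)\dd u .
\end{equation}
Implied constants may depend on the $F_i$, on a smooth weight, and on the parameters $\epsilon,\eta,t$. They never depend on $P$ or $\B$. We assume throughout that $P$ is sufficiently large.

\subsection{Structure of this paper}

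In \S\ref{sec:major} we evaluate the integral over a wide set of major arcs, with the optimal error. In \S\ref{sec:minor} we prove the mean value estimate for the minor arcs. The theorems and Lemma~\ref{lem:ranks} are proved in \S\ref{sec:proofs}.

\section{The circle method}\label{sec:major}

For $\alpha\in\R^R$, $X\geq1$ and $b\in\Q^R$ with denominator $q$, let
\[
Q(\alpha,b;X)=q\,(1+X^2|\alpha-b|).
\]
Fix $\eta\in(0,\frac12)$. Let $\maj$ be the set of $\alpha\in[0,1]^R$ such that $Q(\alpha,b;P)\leq P^{1-\eta}$ for some $b\in\Q^R$, and let $\mnr$ be its complement in $[0,1]^R$. Such a $b$ is unique. Indeed two of them would satisfy
\[
1/qq'\leq|b-b'|\leq P^{-1-\eta}(q+q')/qq'\leq 2P^{-2\eta}/qq' .
\]
By summing over $q\leq Y$ we also find that, for all $Y>0$,
\begin{equation}\label{eq:measure}
\operatorname{meas}\{\alpha\in[0,1]^R: Q(\alpha,b;X)\leq Y\text{ for some }b\}\ll Y^{R+1}X^{-2R}.
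\end{equation}
The result of this section is as follows; it is proved in \S\ref{sec:majorproof}.

\begin{proposition}\label{prop:major}
Suppose that $\kappa_0=\rho/2-R-1$ is positive. Then the sum and integral in \eqref{eq:densities} converge absolutely, and
\[
\int_\maj S(\alpha)\dd\alpha=\frS\frI_\omega P^{n-2R}+O\bigl(P^{n-2R-1}+P^{n-2R-\kappa_0+n\eta}\bigr).
\]
If $\omega$ is smooth, the term $P^{n-2R-1}$ may be omitted.
\end{proposition}

For the rest of the section we assume $\kappa_0>0$, so that $\kappa_0\geq\frac12$ and $n\geq\rho\geq5$. We write
\[
\alpha=b+\theta,\qquad b=a/q,\qquad \Theta=1+P^2|\theta|,\qquad Q=q\Theta,
\]
where $q$ is the denominator of $b$.

\subsection{Complete sums and thin boxes}

\begin{lemma}\label{lem:kernel}
There are $O(q^{n-\rho})$ classes $z$ modulo $q$ with $M(a)z\equiv0\pmod q$, and $G(b)\ll q^{-\rho/2}$.
\end{lemma}

\begin{proof}
The $\rho\times\rho$ minors of $M(\beta)$ have no common zero in $\C^R\setminus\{0\}$. By the Nullstellensatz there are integers $\Delta,k\geq1$ such that each $\Delta\beta_i^k$ lies in the ideal of $\Z[\beta]$ which they generate. If $p\mid q$ then some $a_i$ is prime to $p$. Hence the product of the first $\rho$ elementary divisors $e_1,e_2,\dots$ of $M(a)$ has $p$-adic valuation at most that of $\Delta$. The number of classes is therefore $\prod_i\gcd(e_i,q)\leq\Delta q^{n-\rho}$. Expanding the square shows that $|G(b)|^2$ is at most $q^{-n}$ times this number.
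\end{proof}

If $\mathscr C$ is any box whose sides are at most $P_1,\dots,P_n$, where $P_i\geq1$, then Weyl differencing gives
\begin{equation}\label{eq:weyl}
\Bigl|\sum_{x\in\Z^n\cap\mathscr C}e(\alpha\cdot F(x))\Bigr|^2\ll\sum_{\substack{z\in\Z^n\\|z_i|\leq P_i}}\ \prod_{i=1}^n\min\bigl\{P_i,\|(M(\alpha)z)_i\|^{-1}\bigr\}.
\end{equation}
We need a consequence of this in which no factor $\log P$ is lost.

\begin{lemma}\label{lem:thin}
Let $0<V\leq2P$, and let $\mathscr C$ be a box with one side at most $V$ and the others at most $2P$. If $Q\leq P^{1-\eta}$ and $V\geq q$, then
\begin{equation}\label{eq:thinsum}
\sum_{x\in\Z^n\cap\mathscr C}e(\alpha\cdot F(x))\ll VP^{n-1}q^{-\rho/2}\Theta^{1-\rho/2}Q^\eta .
\end{equation}
For every $\theta\in\R^R$ we have
\begin{equation}\label{eq:thinint}
\int_{\mathscr C}e(\theta\cdot F(x))\dd x\ll VP^{n-1}\Theta^{1-\rho/2+\eta}.
\end{equation}
\end{lemma}

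\begin{proof}
We may apply \eqref{eq:weyl} with $P_1=V$ and $P_2=\dots=P_n=2P$. Since $P|\theta|\leq P^{-\eta}/q$, every $z$ in that sum has $|M(\theta)z|\leq1/4q$. Sort these $z$ into classes according to the integers $s_i,r_i$ defined by
\[
s_i\equiv(M(a)z)_i\pmod q,\quad -q/2<s_i\leq q/2,\qquad r_i=\lfloor P_i(M(\theta)z)_i\rfloor .
\]
Here $|r_i|\ll1+P_iP|\theta|$, which is $O(\Theta)$ and also $O(P_i/q)$. The $i$th factor in \eqref{eq:weyl} is $O(P_i/(1+|r_i|))$ if $s_i=0$, and $O(q/|s_i|)$ otherwise. The sum of these bounds over $s_i$ and $r_i$ is $O(P_i\log2Q)$. Hence \eqref{eq:weyl} is $O(VP^{n-1}(\log 2Q)^nZ)$, where $Z$ is the size of the largest class.

Taking differences within a class, we see that $Z$ is at most the number of $z\in\Z^n$ with
\[
|z_i|\leq2P_i,\qquad M(a)z\equiv0\pmod q,\qquad |(M(\theta)z)_i|\leq1/P_i .
\]
By Lemma~\ref{lem:kernel} these lie in $O(q^{n-\rho})$ residue classes modulo $q$. For $\theta\neq0$, deleting the first row and column of $M(\theta)$ leaves a matrix of rank at least $\rho-2$. By compactness it has a minor of order $\rho-2$ and size $\gg|\theta|^{\rho-2}$. Once the other coordinates of $z$ are fixed, the $\rho-2$ coordinates belonging to this minor are confined to intervals of length $O(P/\Theta)$. This is trivially true also for $\theta=0$. As $V\geq q$ and $P/\Theta\geq q$, we obtain
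\[
Z\ll q^{n-\rho}\,(V/q)\,(P/q)^{n-1}\Theta^{2-\rho}=VP^{n-1}q^{-\rho}\Theta^{2-\rho},
\]
and \eqref{eq:thinsum} follows.

For \eqref{eq:thinint}, apply \eqref{eq:thinsum} with $b=0$ and with $(BP,BV,B^{-2}\theta,B\mathscr C)$ in place of $(P,V,\theta,\mathscr C)$. Then divide by $B^n$ and let $B\to\infty$.
\end{proof}

Taking $V=2P$ in \eqref{eq:thinint}, and using \eqref{eq:superpose} if $\omega$ is smooth, we get
\begin{equation}\label{eq:Sinfty}
S_\infty(\gamma)\ll(1+|\gamma|)^{1-\rho/2+\eta}.
\end{equation}

\subsection{The major arcs}

\begin{lemma}\label{lem:approx}
If $Q\leq P^{1-\eta}$, then
\[
S(\alpha)=P^nG(b)S_\infty(P^2\theta)+O\bigl(P^{n-1}Q^{1-\rho/2+2\eta}\bigr).
\]
If $\omega$ is smooth, the error is $O(1)$.
\end{lemma}

\begin{proof}
Let $f$ be a smooth function supported in $[-2P,2P]^n$. Apply Poisson summation in each residue class modulo $q$, and integrate by parts $A>n$ times at each nonzero frequency. This gives
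\begin{multline}\label{eq:poisson}
\sum_{x\in\Z^n} f(x)e(\alpha\cdot F(x))=G(b)\int f(x)e(\theta\cdot F(x))\dd x\\
+O_A\Bigl(q^A\max_i\int\bigl|\partial_i^A\bigl(f(x)e(\theta\cdot F(x))\bigr)\bigr|\dd x\Bigr).
\end{multline}
On the support of $f$, the derivatives of $e(\theta\cdot F(x))$ of order $j$ are $O_j((\Theta/P)^j)$. If $\omega$ is smooth we take $f(x)=\omega(x/P)$. The error is then $O_A(P^n(Q/P)^A)$, which is $O(1)$ for large $A$.

Now let $\omega=1_\B$ and put $V=qQ^\eta$, so that $q\leq V\leq P/\Theta$. Fix a smooth function $\varphi$ supported in $[-1,1]^n$ with integral $1$, and take
\[
f(x)=\int\varphi(v)1_{P\B+Vv}(x)\dd v .
\]
Then $\int|f|\ll P^n$, and $\int|\partial_i^jf|\ll_j P^{n-1}V^{1-j}$ for $j\geq1$. Since $\Theta/P\leq1/V$, the error in \eqref{eq:poisson} is
\[
\ll_A q^A\,\Theta P^{n-1}V^{1-A}=P^{n-1}Q^{1+\eta-A\eta},
\]
which is acceptable for large $A$.

It remains to replace $f$ by $1_{P\B}$ on both sides of \eqref{eq:poisson}. Translating one coordinate at a time, we can write $1_{P\B}-1_{P\B+Vv}$ as a signed sum of the indicator functions of at most $2n$ boxes of the kind in Lemma~\ref{lem:thin}. By that lemma and Lemma~\ref{lem:kernel}, the replacement costs
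\[
\ll VP^{n-1}q^{-\rho/2}\Theta^{1-\rho/2}Q^\eta=P^{n-1}Q^{1-\rho/2+2\eta}.\qedhere
\]
\end{proof}

\subsection{The proof of Proposition~\ref{prop:major}}\label{sec:majorproof}

\begin{proof}[Proof of Proposition~\ref{prop:major}]
We integrate Lemma~\ref{lem:approx} over $\maj$. If $\omega$ is smooth, the error term contributes $O(1)$. For a box we divide into dyadic ranges of $Q$ and use \eqref{eq:measure}. The error term then contributes
\[
\ll P^{n-2R-1}\sum_{1\leq 2^j\leq P}2^{j(1-\kappa_0+2\eta)}\ll P^{n-2R-1}+P^{n-2R-\kappa_0+3\eta}.
\]
The main term contributes $P^{n-2R}\sum_b G(b)\int S_\infty(\gamma)\dd\gamma$, restricted to the region $q(1+|\gamma|)\leq Y$, where $Y=P^{1-\eta}$. By Lemma~\ref{lem:kernel} and \eqref{eq:Sinfty}, the unrestricted sum and integral converge absolutely, and the omitted region contributes
\[
\ll P^{n-2R}\sum_{q\geq1}q^{-1-\kappa_0}\min\{1,q/Y\}^{\kappa_0-\eta}\ll P^{n-2R}Y^{-\kappa_0+\eta}.
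\]
This is $O(P^{n-2R-\kappa_0+n\eta})$.
\end{proof}

\section{The minor arcs}\label{sec:minor}

In this section we take $\eta=16n^3/T$, where $T>32n^3$ is a fixed integer. We prove the following mean value estimate in \S\ref{sec:minorproof}.

\begin{proposition}\label{prop:minor}
Let $t>0$, and suppose that $\delta=\min\{2,\kappa(t)\}$ is positive. Then
\[
\int_\mnr|S(\alpha)|^t\dd\alpha\ll P^{tn-2R-\delta+tn\eta}.
\]
\end{proposition}

We assume this hypothesis throughout the section. In particular $\rho\geq1$, and Lemma~\ref{lem:kernel} is available, since its proof needs nothing more.

The plan is as follows. A large value of $S(\alpha)$ is caused by a subspace $L\subset\Q^{2n}$ of small covolume. Multiplying $\alpha$ by a prime $p$ carries $L$ to a subspace $L_0$ at a smaller scale, and almost every $p$ is suitable for this purpose. In the other direction, $L_0$ can arise in this way only if a certain linear system is soluble modulo $p$. If that system has no rational solution, then only $O(1)$ primes can occur, and averaging over $p$ gives a saving. If it has a rational solution $b$, then we use the distance from $\alpha$ to $b$.

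\subsection{Lattices}

For $\alpha\in\R^R$ and $X\geq1$ define a linear map of $\R^{2n}=\R^n\times\R^n$ by
\[
g_{\alpha,X}(x,y)=\bigl(x/X,\ X(M(\alpha)x-y)\bigr).
\]
For a subspace $L\subset\Q^{2n}$ put $L_\Z=L\cap\Z^{2n}$. Let $d(L)=d_{\alpha,X}(L)$ be the covolume of $g_{\alpha,X}L_\Z$ in its real span, with $d(0)=1$. We use three standard facts.
\begin{enumerate}
\item[(G1)] We have $d(L\cap L')\,d(L+L')\leq d(L)\,d(L')$.
\item[(G2)] If the points of a lattice in the cube $(-r,r)^{2n}$ span a subspace of dimension $k$, in which the lattice has covolume $D$, then there are $O(r^k/D)$ of them.
\item[(G3)] A lattice of rank $k$ with no nonzero vector shorter than $r$ has covolume $\gg r^k$.
\end{enumerate}
The first is \cite[Lemma~5.6]{EMM}, and the others follow from Minkowski's theorems.

Let $U(\alpha,Z)$ be the number of $(x,y)\in\Z^{2n}$ with $|g_{\alpha,P}(x,y)|<Z$. Take all $P_i=2P$ in \eqref{eq:weyl}. Divide the range of $z$ into $O(1)$ cubes of side less than $P$, and $\R^n/\Z^n$ into cubes of side about $1/2P$. Each pair of cubes contains at most $U(\alpha,1)$ of the pairs $(z,M(\alpha)z)$. Together with \eqref{eq:superpose} and (G2), this gives
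\begin{equation}\label{eq:SU}
|S(\alpha)|^2\ll(P\log P)^nU(\alpha,1),\qquad U(\alpha,1)\ll\max_L d_{\alpha,P}(L)^{-1}.
\end{equation}

For $b\in\Q^R$ let $L_b=\{(x,M(b)x):x\in\Q^n\}$. We call these subspaces \emph{graphs}.

\begin{lemma}\label{lem:graph}
Let $Q=Q(\alpha,b;X)$, let $L\subset\Q^{2n}$ be a subspace, and put $i=\dim(L+L_b)-\dim(L\cap L_b)$. Then
\[
d(L_b)\gg X^{-n}Q^\rho\qquad\text{and}\qquad d(L)\gg(X/Q)^i\,d(L_b).
\]
\end{lemma}

\begin{proof}
Let $q$ be the denominator of $b$, let $\theta=\alpha-b$, and write $g=g_{\alpha,X}$. We have $g(x,M(b)x)=(x/X,XM(\theta)x)$. By Lemma~\ref{lem:kernel}, the $x\in\Z^n$ with $M(b)x\in\Z^n$ form a subgroup of index $\gg q^\rho$. By compactness $M(\theta)$ has $\rho$ eigenvalues of size $\gg|\theta|$. So
\[
d(L_b)\gg q^\rho X^{-n}\det\bigl(I+X^4M(\theta)^2\bigr)^{1/2}\gg X^{-n}Q^\rho .
\]

Taking $x$ to be $q$ times a standard basis vector, we find $n$ independent integer points of $L_b$ whose images under $g$ have length $O(Q/X)$. If $L\cap L_b$ has codimension $i_1$ in $L_b$, we may adjoin $i_1$ of them to a basis of $(L\cap L_b)_\Z$. Hence
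\[
d(L_b)\ll(Q/X)^{i_1}d(L\cap L_b).
\]
Next, if $g(x,y)=(u,v)$ then $q(M(b)x-y)=(q/X)(v-X^2M(\theta)u)$. As a linear function of $(u,v)$ this has norm $O(Q/X)$ and vanishes on $gL_b$. It is a nonzero integer vector when $(x,y)\in\Z^{2n}\setminus L_b$. So the projection of $g\Z^{2n}$ orthogonal to $gL_b$ has all its nonzero vectors of length $\gg X/Q$. By (G3),
\[
d(L+L_b)\gg(X/Q)^{i_2}d(L_b),\qquad i_2=\dim(L+L_b)-n .
\]
Since $i=i_1+i_2$, the result follows from (G1).
\end{proof}

The next bound is needed only for the second case of Theorem~\ref{thm:smooth}. The argument with minors goes back to Birch \cite{Birch}; see also \cite{Dietmann,Schindler1}.

\begin{lemma}\label{lem:sup}
For $\alpha\in\mnr$ we have $S(\alpha)\ll P^{n-\rho/(R+1)+n\eta}$.
\end{lemma}

\begin{proof}
Let $X=c_0P^{2/(R+1)}$ for a small constant $c_0>0$. Let $\mathcal U$ be the set of $(x,y)\in\Z^{2n}$ with $|x|<X$ and $|M(\alpha)x-y|<X/P^2$. Note that $x$ determines $y$. Davenport's shrinking lemma \cite[Lemma~12.6]{Davenport} states that $U(\alpha,1)\ll Z^{-n}U(\alpha,Z)$ for $0<Z\leq1$, because $M(\alpha)$ is symmetric. Hence $U(\alpha,1)\ll(P/X)^n\#\mathcal U$. By \eqref{eq:SU} it suffices to show that
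\begin{equation}\label{eq:U}
\#\mathcal U\ll X^{n-\rho}P^{n\eta}.
\end{equation}

Consider the linear equations $M(b)x=y$ in the unknown $b$, where $(x,y)$ runs over $\mathcal U$. If their coefficient matrix has rank less than $R$, then all these $x$ lie in the kernel of some $M(a)$ with $a\neq0$, and \eqref{eq:U} follows. Suppose the rank is $R$. Every minor of order $R+1$ of the augmented matrix is an integer of size $O(X^{R+1}/P^2)$, and so vanishes. Thus there is a solution $b\in\Q^R$, and $\mathcal U$ spans a subspace $L\subset L_b$.

Let $k=\dim L$. If $k\leq n-\rho$, then $\#\mathcal U\ll X^k$ gives \eqref{eq:U}. Otherwise put $Q=Q(\alpha,b;P)$, which exceeds $P^{1-\eta}$. By (G2) and Lemma~\ref{lem:graph},
\[
\#\mathcal U\ll(X/P)^kd_{\alpha,P}(L)^{-1}\ll X^{n-\rho}(X/Q)^{k-n+\rho}.
\]
As $X/Q\leq P^\eta$, this proves \eqref{eq:U}.
\end{proof}

\subsection{Extremal subspaces}

\begin{definition}\label{def:system}
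For a subspace $L\subset\Q^{2n}$ let $K(L)$ be its projection to the first factor $\Q^n$, let $J(L)=\{y:(0,y)\in L\}$, and put
\[
c(L)=n-\dim K(L)+\dim J(L).
\]
We attach to $L$ the following linear system in the unknown $b\in\Q^R$:
\begin{equation}\label{eq:system}
u\cdot M(b)x=u\cdot y\qquad\text{for all }(x,y)\in L_\Z\text{ and }u\in\Z^n\cap J(L)^\perp .
\end{equation}
We call $L$ \emph{soluble} if \eqref{eq:system} has a rational solution. Let $w(L)$ be the dimension of the solution space of the associated homogeneous system.

Choose bases of $L_\Z$ and $\Z^n\cap J(L)^\perp$. They give three integer matrices: the matrix of the $x$-components of the first basis, and the coefficient matrix and augmented matrix of \eqref{eq:system}. A prime $p$ is \emph{good} for $L$ if none of these drops rank modulo $p$, and \emph{bad} otherwise. This does not depend on the bases.
\end{definition}

We record some consequences of the definition. Since $\dim L=\dim K(L)+\dim J(L)$, we have
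\begin{equation}\label{eq:c}
c(L)=n+\dim L-2\dim K(L)\geq|n-\dim L| .
\end{equation}
If $a$ solves the homogeneous system then $M(a)K(L)\subset J(L)$, so $\rank M(a)\leq c(L)$. By Definition~\ref{def:kappa}, it follows that
\begin{equation}\label{eq:cw}
t\,c(L)/2\geq2w(L)+\delta\qquad\text{whenever }w(L)\geq1 .
\end{equation}
If $b$ solves \eqref{eq:system}, then $L=\{(x,M(b)x+y):x\in K(L),\,y\in J(L)\}$. In that case the number $i$ in Lemma~\ref{lem:graph} equals $c(L)$. A graph $L_b$ has $c(L_b)=0$, and $b$ solves its system.

For $a\in\Z^R$ and a prime $p$, put
\[
\sigma_a(x,y)=(x,y+M(a)x),\qquad \mu_p(x,y)=(x,py).
\]
These maps and their inverses preserve $K$, $J$, $c$, $w$, solubility, and the property of being a graph. Moreover $\sigma_a$ preserves $\Z^{2n}$ and the set of good primes, and $g_{\alpha+a,X}\sigma_a=g_{\alpha,X}$. It follows that the function $h_m$ and the sets of $\alpha$ defined below are periodic modulo $\Z^R$.

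Now put
\[
H=P^{2/T},\qquad P_m=H^{m/2}\quad(0\leq m\leq T),\qquad \tau=H^{-4n},
\]
so that $P_0=1$, $P_T=P$ and $\tau^{n^2}=P^{-\eta/2}$. Let $\Pri$ be the set of primes in $(H,2H]$. Then $\#\Pri\gg H/\log H$.

\begin{definition}
For a subspace $L\subset\Q^{2n}$ of dimension $k$, let
\[
\phi_m(\alpha,L)=\frac{\tau^{k(2n-k)}}{d_{\alpha,P_m}(L)},\qquad h_m(\alpha)=\max_L\phi_m(\alpha,L).
\]
We call $L$ \emph{extremal} for $(\alpha,m)$ if it attains this maximum. Let $\Psi_m(\alpha)$ be the set of $L$ with $\phi_m(\alpha,L)\geq H^{-3n}h_m(\alpha)$.
\end{definition}

Taking $L=0$ shows that $h_m(\alpha)\geq1$. By (G3) we have $h_0(\alpha)\ll1$. By \eqref{eq:SU} we have
\begin{equation}\label{eq:Sh}
|S(\alpha)|^2\ll(P\log P)^nP^{\eta/2}h_T(\alpha).
\end{equation}

\begin{lemma}\label{lem:Psi}
\begin{enumerate}
\item[(i)] The set $\Psi_m(\alpha)$ contains at most one subspace of each dimension.
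\item[(ii)] Only $O(1)$ primes in $\Pri$ are bad for some member of $\Psi_m(\alpha)$.
\item[(iii)] If $Q(\alpha,b;P_m)\leq P^{-\eta}P_m$, then $L_b$ is the only extremal subspace for $(\alpha,m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) This is the argument of \cite{EMM,BQ}. Suppose that $L\neq L'$ in $\Psi_m(\alpha)$ both have dimension $k$, and let $j=k-\dim(L\cap L')\geq1$. By (G1),
\begin{align*}
H^{-6n}h_m(\alpha)^2&\leq\phi_m(\alpha,L)\phi_m(\alpha,L')\\
&\leq\tau^{2j^2}\phi_m(\alpha,L\cap L')\phi_m(\alpha,L+L')\leq H^{-8n}h_m(\alpha)^2 ,
\end{align*}
which is impossible.

(ii) We may assume $\alpha\in[0,1]^R$. If $L\in\Psi_m(\alpha)$ then $d_{\alpha,P_m}(L)\leq H^{3n}$. The entries of $g_{\alpha,P_m}^{-1}$ are $O(P)$, so $L_\Z$ has covolume $P^{O(1)}$, and hence a basis with entries of size $P^{O(1)}$. By Cramer's rule $J(L)^\perp$ is spanned by integer vectors of size $P^{O(1)}$, so $\Z^n\cap J(L)^\perp$ also has such a basis. Each of the three ranks in Definition~\ref{def:system} is therefore attained by a nonzero minor of size $P^{O(1)}$. Such a minor has $O(T)$ prime factors greater than $H$. Now use (i).

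(iii) If $L\neq L_b$ then $i\geq1$ in Lemma~\ref{lem:graph}, so $d_{\alpha,P_m}(L)\gg P^\eta d_{\alpha,P_m}(L_b)$. Hence $\phi_m(\alpha,L)\ll P^{-\eta/2}\phi_m(\alpha,L_b)$.
\end{proof}

We shall work with two sets of $\alpha$. Let $\mathcal E_m$ be the set of $\alpha$ for which some extremal subspace for $(\alpha,m)$ is not a graph. Let $\mathcal S_m$ be the set of $\alpha$ for which there are an extremal subspace $L$ and a solution $b$ of \eqref{eq:system} such that
\[
t\,c(L)/2<\delta\qquad\text{and}\qquad Q(\alpha,b;P_m)>P^{-\eta}P_m .
\]
Both sets are measurable, being defined by countably many inequalities between continuous functions. Integrals over periodic sets are always taken over the part lying in $[0,1]^R$. Put
\[
\lambda=tn/2-2R-\delta .
\]

\begin{lemma}\label{lem:S}
We have $\int_{\mathcal S_m}h_m(\alpha)^{t/2}\dd\alpha\ll P^{tn\eta/2}P_m^{\lambda}$.
\end{lemma}

\begin{proof}
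Write $X=P_m$ and $\kappa'=t\rho/2-R-1$, so that $\delta\leq\kappa'\leq tn/2$. Consider those $\alpha\in\mathcal S_m$ for which $c(L)$ has a given value $c$ and $Y<Q(\alpha,b;X)\leq2Y$. By Lemma~\ref{lem:graph} they satisfy $h_m(\alpha)\ll X^{n-c}Y^{c-\rho}$. By \eqref{eq:measure} they contribute
\[
\ll Y^{R+1}X^{-2R}\bigl(X^{n-c}Y^{c-\rho}\bigr)^{t/2}=X^{tn/2-2R-\kappa'}(X/Y)^{\kappa'-tc/2}.
\]
Here $\kappa'-tc/2>0$. The lemma follows on summing over $c$ and over $Y=2^jP^{-\eta}X$ for $j\geq0$.
\end{proof}

\subsection{Multiplication by a prime}

In this subsection $1\leq m\leq T$.

\begin{lemma}\label{lem:step}
For all $p\in\Pri$, all $\alpha$ and all $L$ we have
\[
H^{-n}\ll\frac{\phi_{m-1}(p\alpha,\mu_pL)}{\phi_m(\alpha,L)}\ll H^n .
\]
If $p$ is good for $L$, this ratio is $\asymp H^{(c(L)-n)/2}$.
\end{lemma}

\begin{proof}
The map $g_{p\alpha,P_{m-1}}\mu_p$ is obtained from $H^{1/2}g_{\alpha,P_m}$ by multiplying the last $n$ coordinates by $p/H$, which lies in $(1,2]$. Also
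\[
(\mu_pL)_\Z=p^{-1}\mu_p\{(x,y)\in L_\Z:x\equiv0\pmod p\}.
\]
The group in braces has index $p^\ell$ in $L_\Z$, where $\ell$ is the rank modulo $p$ of the matrix of $x$-components. With $k=\dim L$, it follows that
\[
d_{p\alpha,P_{m-1}}(\mu_pL)\asymp H^{k/2}p^{\ell-k}d_{\alpha,P_m}(L)\asymp H^{\ell-k/2}d_{\alpha,P_m}(L).
\]
We always have $0\leq\ell\leq k\leq2n$. If $p$ is good then $\ell=\dim K(L)$, and $\ell-k/2=(n-c(L))/2$ by \eqref{eq:c}.
\end{proof}

In particular $H^{-n}\ll h_{m-1}(p\alpha)/h_m(\alpha)\ll H^n$. As $H$ is large, we deduce that
\begin{align}
L\text{ extremal for }(\alpha,m)&\implies\mu_pL\in\Psi_{m-1}(p\alpha),\label{eq:down}\\
\mu_pL\text{ extremal for }(p\alpha,m-1)&\implies L\in\Psi_m(\alpha).\label{eq:up}
\end{align}

\begin{lemma}\label{lem:stay}
If $\alpha\in\mathcal E_m$ and $p\in\Pri$ is good for every member of $\Psi_m(\alpha)$, then $p\alpha\in\mathcal E_{m-1}$.
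\end{lemma}

\begin{proof}
Let $L$ be extremal for $(\alpha,m)$ and not a graph. If the lemma fails, there is a graph $L'$ such that $\mu_pL'$ is extremal for $(p\alpha,m-1)$. By \eqref{eq:up} we have $L'\in\Psi_m(\alpha)$. So $\dim L\neq n$ by Lemma~\ref{lem:Psi}(i), and $c(L)\geq1$ by \eqref{eq:c}. The prime $p$ is good for both $L$ and $L'$, so Lemma~\ref{lem:step} gives
\[
\phi_{m-1}(p\alpha,\mu_pL)\gg H^{(1-n)/2}h_m(\alpha),\qquad
\phi_{m-1}(p\alpha,\mu_pL')\ll H^{-n/2}h_m(\alpha).
\]
This contradicts the extremality of $\mu_pL'$.
\end{proof}

We come to the key lemma. Its first bound may be viewed as a version modulo $p$ of the repulsion principle in \cite{RM}. Its second bound is the source of the extra saving on the minor arcs.

\begin{lemma}\label{lem:count}
Let $\beta\in\R^R$ and $L_0\in\Psi_{m-1}(\beta)$. Let $\nu(L_0)$ be the number of pairs $(p,a)$, with $p\in\Pri$ and $a\in\{0,\dots,p-1\}^R$, such that $p$ is good for $\mu_p^{-1}\sigma_aL_0$. Then
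\[
\nu(L_0)\ll H^{w(L_0)}\,\#\Pri .
\]
If $L_0$ is not soluble, then $\nu(L_0)\ll H^{w(L_0)}$.
\end{lemma}

\begin{proof}
Let $(p,a)$ be such a pair and put $L=\mu_p^{-1}\sigma_aL_0$. The subspaces $L$ and $L_0$ have the same $K$, $J$ and $w$. We claim that $b=-a$ solves the system \eqref{eq:system} for $L_0$ modulo $p$.

To see this, take $(x,y_0)\in(L_0)_\Z$ and $u\in\Z^n\cap J^\perp$. Then
\[
\bigl(x,\ (y_0+M(a)x)/p\bigr)\in L .
\]
Since $p$ is good for $L$, the projection of $L_\Z$ has index prime to $p$ in $K\cap\Z^n$. So there are an integer $s$ prime to $p$ and a vector $y\in\Z^n$ with $(sx,y)\in L$. Hence $s(y_0+M(a)x)-py\in J$. Taking the scalar product with $u$ gives $u\cdot(y_0+M(a)x)\equiv0\pmod p$, as claimed.

The map $\sigma_{-a}\mu_p$ sends $L_\Z$ into $(L_0)_\Z$ and does not change $x$. So each row of the coefficient matrix for $L$ is an integer combination of rows of the coefficient matrix for $L_0$. Both matrices have rank $R-w$ over $\Q$, and the first has this rank modulo $p$. The second therefore also has rank $R-w$ modulo $p$. By the claim, at most $p^w$ vectors $a$ occur with any given $p$. This proves the first bound.

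If $L_0$ is not soluble, its augmented matrix has rank $R-w+1$ over $\Q$. By the claim it has rank $R-w$ modulo $p$. So $p$ is bad for $L_0$, and Lemma~\ref{lem:Psi}(ii) leaves only $O(1)$ choices for $p$.
\end{proof}

\subsection{The proof of Proposition~\ref{prop:minor}}\label{sec:minorproof}

\begin{proof}[Proof of Proposition~\ref{prop:minor}]
Put $I_m=\int_{\mathcal E_m}h_m(\alpha)^{t/2}\dd\alpha$. We shall show that
\begin{equation}\label{eq:recursion}
I_m\ll H^{\lambda/2}(\log H)\,I_{m-1}+P^{tn\eta/2}P_m^\lambda\qquad(1\leq m\leq T).
\end{equation}
By Lemma~\ref{lem:S}, the set $\mathcal S_m$ contributes at most the second term.

For $p\in\Pri$, let $\mathcal A_p$ be the set of $\alpha\in\mathcal E_m\setminus\mathcal S_m$ such that $p$ is good for every member of $\Psi_m(\alpha)$. By Lemma~\ref{lem:Psi}(ii), each $\alpha\in\mathcal E_m\setminus\mathcal S_m$ lies in $\mathcal A_p$ for at least half of the primes $p\in\Pri$. Substituting $\alpha=(\beta+a)/p$, we get
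\begin{equation}\label{eq:average}
\int_{\mathcal E_m\setminus\mathcal S_m}h_m(\alpha)^{t/2}\dd\alpha\leq2\int_{[0,1]^R}\Sigma(\beta)\dd\beta,
\end{equation}
where
\[
\Sigma(\beta)=\frac1{\#\Pri}\sum_{p\in\Pri}p^{-R}\sum_{\substack{a\in\{0,\dots,p-1\}^R\\(\beta+a)/p\in\mathcal A_p}}h_m\Bigl(\frac{\beta+a}p\Bigr)^{t/2}.
\]
By Lemma~\ref{lem:stay}, $\Sigma(\beta)$ vanishes unless $\beta\in\mathcal E_{m-1}$.

Consider one term of $\Sigma(\beta)$, with $\alpha=(\beta+a)/p$. Choose an extremal subspace $L$ for $(\alpha,m)$ which is not a graph. If $b$ solves \eqref{eq:system} for $L$, then $Q(\alpha,b;P_m)>P^{-\eta}P_m$ by Lemma~\ref{lem:Psi}(iii). Since $\alpha\notin\mathcal S_m$, we conclude that
\begin{equation}\label{eq:dichotomy}
\text{either }t\,c(L)/2\geq\delta,\text{ or }L\text{ is not soluble.}
\end{equation}
Put $L_0=\sigma_{-a}\mu_pL$. Then $L_0\in\Psi_{m-1}(\beta)$ by \eqref{eq:down}, and \eqref{eq:dichotomy} also holds for $L_0$. The pair $(p,a)$ is counted by $\nu(L_0)$. Moreover Lemma~\ref{lem:step} gives
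\[
h_m(\alpha)=\phi_m(\alpha,L)\ll H^{(n-c(L_0))/2}h_{m-1}(\beta).
\]
Grouping the terms according to $L_0$, we find that
\[
\Sigma(\beta)\ll H^{tn/4-R}h_{m-1}(\beta)^{t/2}\sum_{L_0}\frac{\nu(L_0)}{\#\Pri}H^{-tc(L_0)/4},
\]
where $L_0$ runs over the members of $\Psi_{m-1}(\beta)$ which satisfy \eqref{eq:dichotomy}. There are at most $2n+1$ of these.

Each term of the last sum is $O(H^{-\delta/2}\log H)$. If $w(L_0)\geq1$, this follows from \eqref{eq:cw} and the first bound in Lemma~\ref{lem:count}. If $w(L_0)=0$ and $t\,c(L_0)/2\geq\delta$, it follows from the first bound alone. In the remaining case $w(L_0)=0$ and $L_0$ is not soluble. The second bound then shows that the term is $O(H^{-1}\log H)$, which suffices because $\delta\leq2$. Thus
\[
\Sigma(\beta)\ll H^{\lambda/2}(\log H)\,h_{m-1}(\beta)^{t/2},
\]
and \eqref{eq:recursion} follows from \eqref{eq:average}.

We have $I_0\ll1$ and $P_m=H^{1/2}P_{m-1}$. Applying \eqref{eq:recursion} $T$ times therefore gives
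\[
I_T\ll P^{\lambda+tn\eta/2}(\log P)^T .
\]
Finally, $\mnr\subset\mathcal E_T\cup\mathcal S_T$. Indeed if $\alpha\in\mnr$ and a graph $L_b$ is extremal for $(\alpha,T)$, then $c(L_b)=0$ and $Q(\alpha,b;P)>P^{1-\eta}$. The proposition now follows from \eqref{eq:Sh} and Lemma~\ref{lem:S}.
\end{proof}

\section{The proof of Theorems~\ref{thm:main}, \ref{thm:smooth} and~\ref{thm:general}}\label{sec:proofs}

Given $\epsilon\in(0,1)$, we choose the integer $T$ so large that $\eta=16n^3/T$ satisfies $\eta<\frac12$ and $n\eta\leq\epsilon$.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Proposition~\ref{prop:minor} with $t=1$ gives
\[
\int_\mnr|S(\alpha)|\dd\alpha\ll P^{n-2R-\min\{2,\kappa\}+\epsilon}.
\]
Since $\kappa_0\geq\kappa>0$, Proposition~\ref{prop:major} applies. Adding the two estimates proves both formulae.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:smooth}]
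By Lemma~\ref{lem:ranks}(i) we have $\kappa\geq n/2-2R$. So Theorem~\ref{thm:general} implies Theorem~\ref{thm:main}, and also the case $n\leq4R+4$ of Theorem~\ref{thm:smooth}.

Now let $n\geq4R+4$ and put $t=(4R+4)/n\leq1$. Then $\kappa(t)\geq2$ and $\rho\geq n-R+1$ by Lemma~\ref{lem:ranks}(i). Proposition~\ref{prop:minor} and Lemma~\ref{lem:sup} give
\begin{align*}
\int_\mnr|S(\alpha)|\dd\alpha&\leq\sup_{\alpha\in\mnr}|S(\alpha)|^{1-t}\int_\mnr|S(\alpha)|^t\dd\alpha\\
&\ll P^{n-2R-2-(1-t)(n-R+1)/(R+1)+\epsilon}.
\end{align*}
This is $O(P^{n-2R-\delta+\epsilon})$, with $\delta$ as in Theorem~\ref{thm:smooth}. We also have $\delta\leq n/2-2R\leq\kappa_0$, so the error in Proposition~\ref{prop:major} is acceptable.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ranks}]
(i) We first show that each subspace $W\subset\C^R$ of dimension $w\geq1$ contains a vector $\beta$ with
\begin{equation}\label{eq:generic}
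\rank M(\beta)\geq n-R+w .
\end{equation}
Choose $\beta\in W\setminus\{0\}$ with $M(\beta)$ of maximal rank, and let $K$ be its kernel. Let $\beta'\in W$. For small $s$ the matrix $M(\beta+s\beta')$ has no larger rank, so its Schur complement on $K$ vanishes. That complement is $s\,M(\beta')|_{K\times K}+O(s^2)$, so $\beta'\cdot F$ vanishes on $K$.

The conditions $F_1=\dots=F_R=0$ thus amount to at most $R-w$ equations on $K$. If $\dim K>R-w$, they have a nonzero solution $x\in K$. Since $M(\beta)x=0$, the Jacobian matrix has rank less than $R$ at $x$. This is a contradiction, and \eqref{eq:generic} follows.

Taking $w=1$ gives $\rho\geq n-R+1$. A rational subspace $W$ is Zariski dense in its complex span, so $r(W)\geq n-R+w$ when $\dim W=w\geq1$. Hence
\begin{gather*}
\frac\rho2-R-1\geq\frac{n-3R-1}2\geq\frac n2-2R,\\
\frac{r(W)}2-2w\geq\frac n2-2R+\frac{3(R-w)}2\geq\frac n2-2R .
\end{gather*}
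For $t=(4R+4)/n$ we have
\begin{gather*}
\frac{t\rho}2-R-1\geq2+(R-1)\Bigl(1-\frac{2R+2}n\Bigr)\geq2,\\
\frac{t\,r(W)}2-2w\geq2+(R-w)\Bigl(2-\frac{2R+2}n\Bigr)\geq2 .
\end{gather*}

(ii) If $R=1$ then $\rho\geq9$, and $\kappa\geq\frac52$. If $R\geq2$, every nonzero real combination of the forms has rank at least $4R+9$. So $r(W)/2-2\dim W\geq\frac92$ for all $W\neq0$. The real and imaginary parts of a complex matrix of rank $\rho$ have rank at most $2\rho$. Hence $2\rho\geq4R+9$, so $\rho\geq2R+5$ and $\rho/2-R-1\geq\frac32$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BQ} Y. Benoist and J.-F. Quint, Random walks on finite volume homogeneous spaces, \emph{Invent. Math.} 187 (2012), 37--59.

\bibitem{Birch} B. J. Birch, Forms in many variables, \emph{Proc. Roy. Soc. Ser. A} 265 (1962), 245--263.

\bibitem{BGHM} P. Buterus, F. G\"otze, T. Hille and G. Margulis, Distribution of values of quadratic forms at integral points, \emph{Invent. Math.} 227 (2022), 857--961.

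\bibitem{Davenport} H. Davenport, \emph{Analytic methods for Diophantine equations and Diophantine inequalities}, 2nd ed., Cambridge University Press, 2005.

\bibitem{Dietmann} R. Dietmann, Weyl's inequality and systems of forms, \emph{Q. J. Math.} 66 (2015), 97--110.

\bibitem{EMM} A. Eskin, G. Margulis and S. Mozes, Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture, \emph{Ann. of Math.} 147 (1998), 93--141.

\bibitem{Gotze} F. G\"otze, Lattice point problems and values of quadratic forms, \emph{Invent. Math.} 157 (2004), 195--226.

\bibitem{HB} D. R. Heath-Brown, A new form of the circle method, and its application to quadratic forms, \emph{J. Reine Angew. Math.} 481 (1996), 149--206.

\bibitem{KY} W. Kim and K. Yeon, On systems of quadratic forms in many variables, arXiv:2611.40098.

\bibitem{LRV} J. Li, S. L. Rydin Myerson and P. Vishe, A two-dimensional delta symbol method and its application to pairs of quadratic forms, arXiv:2411.11355.

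\bibitem{Munshi} R. Munshi, Pairs of quadrics in 11 variables, \emph{Compos. Math.} 151 (2015), 1189--1214.

\bibitem{RM} S. L. Rydin Myerson, Quadratic forms and systems of forms in many variables, \emph{Invent. Math.} 213 (2018), 205--235.

\bibitem{Schindler1} D. Schindler, A variant of Weyl's inequality for systems of forms and applications, in \emph{Advances in the theory of numbers}, Fields Inst. Commun. 77 (2015), 207--218.

\bibitem{Schindler2} D. Schindler, Counting rational points on hypersurfaces and higher order expansions, \emph{J. Number Theory} 173 (2017), 332--370.

\bibitem{VW} R. C. Vaughan and T. D. Wooley, The asymptotic formula in Waring's problem: higher order expansions, \emph{J. Reine Angew. Math.} 742 (2018), 17--46.

\end{thebibliography}

\end{document}
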